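\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\fH{{\bf H}}
\def\gF{{\mathfrak F}}
\def\bR{{\mathbb R}}
\def\bC{{\mathbb C}}
\def\cB{{\cal B}}
\def\cK{{\cal K}}
\def\cM{{\cal M}}
\def\cN{{\cal N}}
\def\cO{{\cal O}}
\def\cP{{\cal P}}
\def\Om{\Omega}
\def\si{\sigma}
\def\ga{\gamma}
\def\ep{\epsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{\bf Interacting de Sitter quantum scalar field\\ and horizon holography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small {\bf Abstract}.
We prove that the $P(\phi)_2$ field on two-dimensional de Sitter spacetime becomes a free chiral field when it is restricted to the cosmological horizon, and that this restriction is a unitary equivalence. The result is non-perturbative. It holds for every positive mass and every interaction polynomial bounded below, at any coupling strength. It follows that the interacting theory has a hidden $SL(2,\bR)$ symmetry, that scattering in the static patch is asymptotically complete, and that out-of-time-order correlators factorize at late times.}

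\section{Introduction}

Our starting point is the work of Pinamonti \cite{P}. He showed that the restriction of the free scalar field on four-dimensional de Sitter (dS) spacetime to the cosmological horizon is a conformal theory, unitarily equivalent to the bulk theory. Fields on horizons had been studied earlier by Sewell \cite{Se} and by Kay and Wald \cite{KW}. Dappiaggi, Moretti and Pinamonti later extended the bulk-to-horizon map to a class of asymptotically dS universes and used it to construct Hadamard states \cite{DMP}. The description of a static patch by fields on its horizon also appears in current work on observer algebras \cite{CK}. The proofs of equivalence use the linearity of the field equation, which reduces the problem to the one-particle space.

For interacting fields much less is known. Model-independent approaches define horizon algebras in terms of bulk regions \cite{GL}, or take the equality of the wedge algebra and the horizon algebra as their starting point \cite{Sch}. They do not decide whether the restricted field itself generates the bulk observables. Scattering between the two horizons of a static patch has been computed at leading order in a cubic coupling \cite{AN}. The light-front solution of the 't Hooft model on $dS_2$ proceeds from the expectation that the horizon Fock vacuum is the interacting dS vacuum \cite{Be}.

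The missing statement is one of asymptotic completeness, for massless radiation at positive temperature. Completeness is known for the massive, spatially cut off $P(\phi)_2$ Hamiltonian at zero temperature \cite{DG}, for models with factorizing $S$-matrix \cite{Le}, and for an oscillator with a small bounded anharmonicity in a heat bath \cite{Ma}. None of these results covers the present situation.

Here we prove the unitary equivalence for all the $P(\phi)_2$ models on $dS_2$ \cite{FHN,BJM,JM}, with no cutoff and no smallness assumption. To our knowledge this was not known for any non-Gaussian $P(\phi)_2$ model, even at weak coupling. We work in two dimensions, not four. In four dimensions no interacting model has been constructed, and fields with anomalous dimensions are not expected to admit a restriction to null surfaces \cite{BCFM}.

The proof has three ingredients. First, the distance between the bulk algebra and the horizon algebra, suitably defined, is either zero or at least $1/2$. Second, this distance is small when the mass is large. Third, a rapidly oscillating wave sent in from the past horizon makes the field behave, for as long as we wish, as if its mass were slightly larger. This allows us to lower the mass in finitely many steps. The idea of relating asymptotic completeness to control through the incoming field comes from the work of Gohm, Haag and K\"ummerer on quantum Markov chains \cite{GHK}. The production of new effective forces by fast oscillations is a known device in control theory \cite{AS}.

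Section 2 fixes the geometry, and Section 3 collects what we need about the interacting model. In Section 4 we restrict the field to the horizon. Section 5 contains the main theorem and its proof, and Section 6 applies it to scattering and thermalization. Two Gaussian estimates are proved in the Appendix.

\section{de Sitter spacetime}

We set the dS radius equal to one. The spacetime is the hyperboloid $-(X^0)^2+(X^1)^2+(X^2)^2=1$. On the {\it static patch} $X^2>|X^0|$ we use the coordinates $(t,x)\in\bR^2$ defined by
$$
X^0=\frac{\sinh t}{\cosh x},\qquad X^1=\tanh x,\qquad X^2=\frac{\cosh t}{\cosh x}.
$$
The metric is
$$
ds^2=\rho(x)(-dt^2+dx^2),\qquad \rho(x)=\cosh^{-2}x .
$$
Translations of $t$ are boosts of $SO_0(1,2)$. The line $t=0$ is half of the Cauchy circle $X^0=0$, which is also the equator of the Euclidean sphere $S^2$.

The {\it cosmological horizon} $\fH=\{X^0=X^2\}$ consists of two null lines. We label its points by $V=X^0\in\bR$ and $s=X^1=\pm1$. The half $\fH^>=\{V>0\}$ is the future boundary of the patch, and on it we put $u=\log V$. The outgoing ray $x=s(t-u)$ tends to the point $(u,s)$ of $\fH^>$ as $t\to+\infty$. Time reflection maps $\fH$ to the horizon $\fH_1$, which contains the past boundary of the patch.

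\section{Interacting quantum scalar field on de Sitter spacetime}

\subsection{Fock space.}

Let $\gF$ be the Fock space of the free field of mass $m>0$ on $dS_2$. We denote by $\Om_0$ the Bunch--Davies vacuum, by $N$ the number operator and by $L_0$ the generator of $t$-translations. Let $\phi(x)$ and $\pi(x)=\partial_t\phi(x)$ be the fields at $t=0$. For real $z_0,z_1\in C_0^\infty(\bR)$ put
$$
\Phi(z)=\int (z_1\phi-z_0\pi)\,dx,\qquad W(z)=e^{i\Phi(z)},\qquad\text{so that}\quad W(z)^*\phi\, W(z)=\phi+z_0 .
$$
The $W(z)$ generate the von Neumann algebra $\cM$ of the static patch, which is a factor of type III. The free evolution is $\si^0_t={\rm Ad}\,e^{itL_0}$.

Let $\cK$ be the real Hilbert space obtained by completing the data $z$ in the norm $\|\Phi(z)\Om_0\|$. Fix an even number $n\ge4$. By a {\it Wick polynomial} we mean a normal ordered polynomial $X$ of degree at most $n$ in the fields $\Phi$, with real kernels $w_l\in\cK^{\otimes l}$. We put $\tn{X}=\sum_l\|w_l\|$. The usual number operator estimate reads
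\begin{equation}\label{Nest}
\|X\psi\|\le c_n\tn{X}\,\|(N+1)^{n/2}\psi\| .
\end{equation}
The closure of $X$ is symmetric. If the kernels are built on a closed subspace $\cK_0\subset\cK$, it is affiliated with the algebra generated by the $W(z)$, $z\in\cK_0$.

The covariance $C_m(x,y)$ of $\phi$ is the kernel of $(-\Delta_{S^2}+m^2)^{-1}$ on the equator. It is positive, it decreases with $m$, and its singularity is logarithmic. For bounded real $g$,
\begin{equation}\label{kernel}
\tn{{\textstyle\int}\rho\, g\,\wick{\phi^l}\,dx}^2=\iint\rho(x)\rho(y)g(x)g(y)\,C_m(x,y)^l\,dx\,dy .
\end{equation}
The Schwarz inequality and $\int_{|x|>r}\rho\le4e^{-2r}$ then give
\begin{equation}\label{tail}
\tn{{\textstyle\int}\rho\, g\,\wick{\phi^l}\,dx}\le C\|g\|_\infty\, e^{-r}\qquad\text{if $g=0$ on $(-r,r)$.}
\end{equation}

\subsection{The interaction.}

Let $\cP$ be the set of real polynomials $P$ of degree $n$ with positive leading coefficient and $P(0)=0$. We write $|P-Q|$ for the distance between the coefficient vectors. Define
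$$
I_P=\int\rho(x)\,\wick{P(\phi(x))}\,dx,\qquad \widehat P(\lambda)=P(\lambda)+\tfrac12m^2\lambda^2 .
$$
Consider the Gaussian field on $S^2$ with covariance $(-\Delta_{S^2}+m^2)^{-1}$, and identify $\gF$ with the $L^2$ space of its restriction to the equator. Let $\Sigma_P$ be the integral of $\wick{P}$ over a hemisphere. The {\it interacting vacuum} $\Om_P\in\gF$ is the normalized conditional expectation of $e^{-\Sigma_P}$ given the field on the equator. We call $\omega_P$ the corresponding state.

We take the following results from the construction of the model \cite{FHN,BJM,JM}. For the general form of the first two see \cite{KL}.
\begin{itemize}
\item[(i)] $L_0+I_P$ is essentially self-adjoint on $D(L_0)\cap D(I_P)$. If $H_P$ is its closure, the unitaries $\Gamma_t=e^{itH_P}e^{-itL_0}$ belong to $\cM$. The interacting evolution of $\cM$ is $\si^P_t={\rm Ad}\,e^{itH_P}$.
\item[(ii)] $\Om_P$ is cyclic and separating for $\cM$, and $\omega_P$ is a KMS state for $\si^P$ at $\beta=2\pi$. The modular conjugation $J$ is that of the free field and implements $(X^0,X^2)\mapsto(-X^0,-X^2)$. The group $U_P(t)\,a\Om_P=\si^P_t(a)\Om_P$ has a generator which extends $L_0+I_P-JI_PJ$.
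\item[(iii)] $U_P$ and the free rotations generate a unitary representation of $SO_0(1,2)$ which fixes $\Om_P$. With $\cM$ as wedge algebra it defines a local, covariant, weakly additive net. Time reflection is an antiunitary symmetry.
\end{itemize}

\noindent{\bf Remarks:}

\noindent{\bf (a)} By \cite[Prop.~5.1]{BB}, time averages of elements of $\cM$ are central, hence scalar. So $\Om_P$ is the only invariant vector, up to a factor. The Howe--Moore theorem \cite{HM} states that the matrix elements of a unitary representation of $SO_0(1,2)$ without invariant vectors vanish at infinity. Thus $U_P(t)\to|\Om_P\rangle\langle\Om_P|$ weakly as $|t|\to\infty$. Since $\cM'\Om_P$ is dense, it follows that for $a,b\in\cM$
\begin{equation}\label{mix}
\si^P_t(a)\to\omega_P(a)\ \text{ weakly},\qquad \|b\,\si^P_t(a)\Om_P\|\to\|b\Om_P\|\,\|a\Om_P\| .
\end{equation}
The same holds for the free field.

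\noindent{\bf (b)} The number $\Lambda_P=\|(N+1)^{n/2}\Om_P\|$ is finite and locally bounded on $\cP$, and $\Om_P$ depends continuously on $P$. For fixed $P$, $\Lambda_P$ is bounded uniformly in $m\ge1$. This is proved in Appendix A.1.

\noindent{\bf (c)} We shall use the standard mass shift identity \cite{GRS,Si}. Let $m'\ge m$, and let $c(m')=(C_m-C_{m'})(x,x)$, which is a continuous increasing function of $m'$. The Euclidean measure of the model with mass $m'$ and polynomial $P$ equals that of the model with mass $m$ and polynomial
\begin{equation}\label{shift}
P_{m'}=e^{\frac12c(m')\partial_\lambda^2}P+\tfrac12(m'^2-m^2)\lambda^2-{\rm const}\ \in\cP .
\end{equation}
The vacuum and the dynamics are reconstructed from this measure, so the two models are unitarily equivalent. The equivalence is multiplication by the square root of the relative density of the two Gaussian measures on the equator. Hence it also intertwines the operators $W(z)$.

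\subsection{Classical waves.}

Let $z(t,x)$ be a real smooth solution of the {\it massless} equation $\partial_t^2z=\partial_x^2z$ on a time interval, with compact support in $x$. Put
\begin{equation}\label{G}
W_t[z]=W\big(z(t,\cdot),\partial_tz(t,\cdot)\big),\qquad
G_t=\int\rho(x)\,\wick{\widehat P(\phi(x)+z(t,x))-\widehat P(\phi(x))}\,dx .
\end{equation}

\begin{lemma}\label{duhamel}
Let $P,Q\in\cP$ and $\psi_t=e^{-itH_Q}\Om_Q$. Then $\psi_t\in D(L_0)$, and $\|X\psi_t\|=\|X\Om_Q\|$ for every Wick polynomial $X$. Moreover
$$
\frac{d}{dt}\,e^{itH_P}W_t[z]\psi_t=i\,e^{itH_P}W_t[z]\,(G_t+I_P-I_Q)\psi_t .
$$
\end{lemma}

\begin{proof}
We have $\psi_t=y_t\Om_Q$, where $y_t=e^{-itH_Q}U_Q(t)$ is a unitary in $\cM'$. This gives the equality of norms.

The space ${\cal D}=D(L_0)\cap D(N^{n/2})$ is a core for $L_0$. By (ii), $\Om_Q$ is orthogonal to $(L_0+I_Q-JI_QJ){\cal D}$. Since $\Om_Q\in D(N^{n/2})$, we get $\Om_Q\in D(L_0)\cap D(I_Q)$. Thus $\psi_t\in D(H_Q)\cap D(I_Q)$, and testing on ${\cal D}$ again gives $\psi_t\in D(L_0)$.

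Since $\|\Phi(k)\psi_t\|\le C\|k\|$ for $k\in\cK$, Weyl operators along $C^1$ curves in $\cK$ may be differentiated on $\psi_t$. In particular $W_t[z]\psi_t\in D(L_0)$. This vector equals $y_tW_t[z]\Om_Q$, so it also lies in $D(I_P)$. The free equation $(\partial_t^2-\partial_x^2+m^2\rho)\phi=0$ and the Weyl relations give
$$
\frac{d}{dh}\Big|_{h=0}\si^0_h(W_{t+h}[z])\,\psi_t=iW_t[z]\,m^2\!\int\rho\,\big(z\phi+\tfrac12z^2\big)dx\;\psi_t .
$$
This is the mass term of $G_t$. The remaining terms are $i(I_PW_t[z]-W_t[z]I_Q)\psi_t$, and conjugation by $W_t[z]$ shifts $\phi$ by $z$.
\end{proof}

\section{Horizon quantum field}

\subsection{The free theory on the horizon.}

As in \cite{P}, the horizon theory lives on the Fock space $\gF_\fH$ over $L^2(\bR^+,dE)\otimes\bC^2$, with vacuum $|0\rangle_\fH$ and two-point function
$$
\langle\partial\phi_\fH(V,s)\,\partial\phi_\fH(V',s')\rangle=-\frac{\delta_{ss'}}{4\pi(V-V'-i0)^2}.
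$$
The field is smeared with forms, $j(f)=2\int_\fH\phi_\fH\,df$, and $[j(f),j(g)]=2i\int_\fH f\,dg$. If $f$ is real and supported in $\fH^>$, and $\tilde f$ is its Fourier transform in $u$, then
\begin{equation}\label{hnorm}
\|j(f)|0\rangle_\fH\|^2=\sum_s\int\frac{dk}{2\pi}\,k\coth(\pi k)\,|\tilde f(k,s)|^2\le C\|f\|_{H^1}^2 .
\end{equation}

To a real $f\in C_0^\infty(\fH^>)$ we associate the outgoing wave $z_f(t,x)=f(t-|x|,{\rm sign}\,x)$, which solves the massless equation for large $t$. For the free or the interacting evolution $\si$, an integration by parts shows that $\si_t(W_t[z_f])$ is the exponential of $-2i\int f\,\partial_u\phi\,du$. Here $2\partial_u=\partial_t-\partial_{|x|}$, and the integral runs over a part of the slice at time $t$ which tends to ${\rm supp}f\subset\fH^>$. The {\it restriction of the field to the horizon} is the limit of this operator as $t\to+\infty$.

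For the free field this limit is a matter of linear scattering theory \cite{DK}. The operator $-\partial_x^2+m^2\rho$ has purely absolutely continuous spectrum and complete wave operators, and $\omega_0$ is the associated quasi-free KMS state. Hence the map from a solution to its outgoing profile $f$ is a symplectic isometry of $\cK$ onto the completion of $C_0^\infty(\fH^>)$ in the norm (\ref{hnorm}). Its second quantization is the two-dimensional form of the result of \cite{P}. We use it to identify $\gF$ with $\gF_\fH$ and $\Om_0$ with $|0\rangle_\fH$. Then
$$
\si^0_t(W_t[z_f])\to e^{ij(f)}\ \text{ strongly},\qquad \si^0_t(j(f))=j(f(\cdot-t)),\qquad \cM=\cO(-\infty,\infty).
$$
Here $\cO(T_1,T_2)$ is the von Neumann algebra generated by the $e^{ij(f)}$ with $f$ supported in $T_1<u<T_2$. Algebras of disjoint intervals commute.

In this picture the interaction is concentrated near $u=0$. For $t\ge0$ let $d(t)$ be the infimum of $\tn{I_P-X}$ over the Wick polynomials $X$ whose kernels are built on the closed span of the profiles supported in $|u|<t$.

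\begin{lemma}\label{local}
The function $d$ is integrable on $[0,\infty)$. For fixed $P$, $\int_0^\infty d(t)\,dt\to0$ as $m\to\infty$.
\end{lemma}

\noindent The proof is in Appendix A.2.

\subsection{Restriction of the interacting field.}

\begin{proposition}\label{moller}
For every $a\in\cM$ the strong limits
$$
\ga_\pm(a)=\lim_{t\to\pm\infty}\si^P_t\si^0_{-t}(a)=\lim_{t\to\pm\infty}\Gamma_ta\Gamma_t^*
$$
exist. The maps $\ga_\pm$ are normal injective $*$-endomorphisms of $\cM$, with $\omega_P\circ\ga_\pm=\omega_0$ and $\si^P_t\circ\ga_\pm=\ga_\pm\circ\si^0_t$. Furthermore
\begin{equation}\label{restr}
\lim_{t\to+\infty}\si^P_t(W_t[z_f])=\ga_+(e^{ij(f)}) .
\end{equation}
\end{proposition}

\begin{proof}
For $z=z_f$ we have $\|G_t\Om_P\|\le Ce^{-t}$, by (\ref{Nest}) and (\ref{tail}). Lemma \ref{duhamel} with $Q=P$ shows that the left side of (\ref{restr}) converges on $\Om_P$. It converges strongly because $\Om_P$ is separating.

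On bounded subsets of $\cM$ the strong topology is given by either of the norms $\|a\Om_0\|$ and $\|a\Om_P\|$. The first is invariant under $\si^0$ and the second under $\si^P$. Hence the maps $\si^P_t\si^0_{-t}$ are equicontinuous on bounded sets. It follows that $\si^P_t\si^0_{-t}(e^{ij(f)})$ has the same limit as $\si^P_t(W_t[z_f])$. By Kaplansky's density theorem, $\ga_+(a)$ then exists for all $a$.

A strong limit of automorphisms is a $*$-homomorphism, and the intertwining property is immediate. Free mixing gives $\omega_P(\ga_+(a))=\lim\omega_P(\si^0_{-t}(a))=\omega_0(a)$. Both states are faithful and normal, so $\ga_+$ is injective and normal. Time reflection gives the statements for $\ga_-$.
\end{proof}

Thus the restriction of the interacting field to $\fH^>$ is a free chiral field in its vacuum state, and it generates the algebra $\cN_+=\ga_+(\cM)$. In the same way $\cN_-=\ga_-(\cM)$ is generated by the restriction to the past boundary, that is, by the limits of $\si^P_t(W_t[z])$ as $t\to-\infty$ for incoming waves $z$. So far we know only that $a\Om_0\mapsto\ga_+(a)\Om_P$ is an isometry. The bulk could still contain observables which are not functions of the horizon field.

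\section{Holography and conformal symmetry}

Our main result excludes this possibility.

\begin{theorem}\label{main}
For every $m>0$ and every $P\in\cP$,
$$
\cN_+=\cN_-=\cM .
$$
Consequently there is a unique unitary operator $U:\gF\to\gF_\fH$ such that
$$
U\Om_P=|0\rangle_\fH,\qquad U\Big(\lim_{t\to+\infty}\si^P_t(W_t[z_f])\Big)U^*=e^{ij(f)}
$$
for all real $f\in C_0^\infty(\fH^>)$. It maps the algebra of the static patch onto the algebra of $\fH^>$, and the interacting evolution $U_P(t)$ to the dilations $V\mapsto e^tV$.
\end{theorem}

The second part follows from the first: $U$ is the inverse of the isometry above, whose range is then all of $\gF$. We call $P$ {\it complete} if $\cN_-=\cM$. By time reflection this is equivalent to $\cN_+=\cM$.

The algebra $\cN_-$ is invariant under the modular group of $\omega_P$. By Takesaki's theorem \cite{Ta} there is a conditional expectation $E:\cM\to\cN_-$ with $E(a)\Om_P=e\,a\Om_P$, where $e$ is the projection onto $\overline{\cN_-\Om_P}$. The projection $e$ commutes with $\cN_-$ and with $U_P(t)$. We measure the failure of completeness by
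$$
\Delta_P=\sup\{\|(1-e)a\Om_P\|\;:\;a\in\cM,\ \|a\|\le1\}.
$$

\subsection{A criterion for completeness.}

\begin{lemma}\label{gap}
If $\Delta_P<1/2$, then $P$ is complete.
\end{lemma}

\begin{proof}
If $\cN_-\ne\cM$, there is $a\in\cM$ with $E(a)=0$ and $\|a\|=1$. Let $0<\ep<1$. Since $\cM$ is a type III factor on a separable space, there is an isometry $v\in\cM$ whose range is the spectral subspace of $|a|$ for $[1-\ep,1]$. Then
$$
1-\ep\le\|av\Om_P\|\le\|aE(v)\Om_P\|+\|a(1-e)v\Om_P\| .
$$
The last term is at most $\Delta_P$. So is the one before it, because $aE(v)$ is a contraction annihilated by $E$. Hence $\Delta_P\ge1/2$.
\end{proof}

\subsection{Large mass.}

Consider the observables which commute with all the radiation that has left the patch before the retarded time $T$. In the free and in the interacting theory they form the algebras
$$
\cB_T=\cM\cap\cO(-\infty,T)',\qquad \cB^P_T=\cM\cap\ga_+(\cO(-\infty,T))' .
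$$
These decrease with $T$, and $\si^0_t(\cB_T)=\cB_{T+t}$, $\si^P_t(\cB^P_T)=\cB^P_{T+t}$. The next lemma shows that $\ga_+$ on early radiation, and $\ga_-$ on late observables, are implemented by operators close to the identity.

\begin{lemma}\label{inter}
For $R\ge0$ put $\delta(R)^2=2c_n\Lambda_P\int_R^\infty d(t)\,dt$. There are contractions $v_\pm=v^P_\pm(R)$ in $\cM$ such that
$$
\ga_+(a)v_+=v_+a\quad\text{for } a\in\cO(-\infty,-R),\qquad
\ga_-(b)v_-=v_-b\quad\text{for } b\in\cB_R,
$$
and such that $\|(v_\pm-1)\Om_P\|$ and $\|(v_\pm^*-1)\Om_P\|$ are at most $\delta(R)$.
\end{lemma}

\begin{proof}
For the sign $+$ let ${\cal A}=\cO(-\infty,-R)$ and $t\ge0$. For the sign $-$ let ${\cal A}=\cB_R$ and $t\le0$. Put ${\cal R}={\cal A}\vee\cM'$ and $\xi_t=\Gamma_t^*\Om_P=e^{itL_0}\psi_t$, where $\psi_t=e^{-itH_P}\Om_P$. For $Z\in{\cal R}$ and $Z_t=e^{-itL_0}Ze^{itL_0}$,
$$
\frac{d}{dt}\langle\xi_t,Z\xi_t\rangle=i\langle I_P\psi_t,Z_t\psi_t\rangle-i\langle\psi_t,Z_tI_P\psi_t\rangle .
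$$
In both cases $Z_t$ commutes with $\cO(-R-|t|,R+|t|)$. The right side is therefore unchanged if $I_P$ is replaced by $I_P-X$, with $X$ as in the definition of $d(R+|t|)$. By Lemma \ref{duhamel} and (\ref{Nest}), its modulus is at most $2c_n\Lambda_P\,d(R+|t|)\|Z\|$. So the states defined on ${\cal R}$ by $\xi_t$ and $\Om_P$ are at norm distance at most $\delta(R)^2$.

We use the theorem of Bures and Uhlmann \cite{BU}: if two unit vectors $\xi,\xi'$ define states at norm distance $\ep$ on a von Neumann algebra ${\cal R}$, there is a contraction $c\in{\cal R}'$ with $\langle c\xi,\xi'\rangle\ge1-\ep/2$. It gives contractions $c_t\in{\cal A}'\cap\cM$ such that $v_t=\Gamma_tc_t^*$ satisfies
$$
\langle\Om_P,v_t\Om_P\rangle\ge1-\tfrac12\delta(R)^2,\qquad (\Gamma_ta\Gamma_t^*)\,v_t=v_ta\quad\text{for }a\in{\cal A}.
$$
Let $v_\pm$ be a weak limit point of $v_t$ as $t\to\pm\infty$. Both relations pass to the limit, the second because $\Gamma_ta^*\Gamma_t^*$ converges strongly. For a contraction, the first relation implies the stated bounds.
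\end{proof}

The intertwining relation and its adjoint give
\begin{equation}\label{incl}
v_+(R)\,\cB_{-R}\,v_+(R)^*\subset\cB^P_{-R},\qquad v_+(R)^*\,\cB^P_{-R}\,v_+(R)\subset\cB_{-R}.
\end{equation}
As $R\to\infty$, $v_\pm(R)\to1$ $*$-strongly. Since $\cB_{-R}\supset\cO(-R,\infty)$, the $*$-algebra $\bigcup_T\cB^P_T$ is strongly dense in $\cM$. By Kaplansky's theorem, {\it in the definition of $\Delta_P$ it suffices to take contractions which belong to some $\cB^P_T$}.

\begin{proposition}\label{heavy}
We have $\Delta_P\le4\delta(0)$. In particular, a given $P$ is complete for all sufficiently large masses.
\end{proposition}

\begin{proof}
Let $a\in\cB^P_T$ be a contraction, $a_\tau=\si^P_\tau(a)$ and $v_\pm=v_\pm(0)$. For $\tau\ge-T$ we have $a_\tau\in\cB^P_0$, so $b=v_+^*a_\tau v_+$ lies in $\cB_0$. Using $\ga_-(b)v_-=v_-b$ we find
$$
\ga_-(b)\Om_P-a_\tau\Om_P=\ga_-(b)(1-v_-)\Om_P+v_-v_+^*a_\tau(v_+-1)\Om_P+(v_-v_+^*-1)a_\tau\Om_P .
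$$
Each of the first two terms has norm at most $\delta(0)$. By (\ref{mix}), the norm of the third has a limit not exceeding $2\delta(0)$ as $\tau\to\infty$. The vector $\ga_-(b)\Om_P$ is in the range of $e$, and $\|(1-e)a_\tau\Om_P\|$ does not depend on $\tau$. This proves the inequality.

By Lemma \ref{local} and Remark (b) of Section 3, $\delta(0)\to0$ as $m\to\infty$. Now apply Lemma \ref{gap}.
\end{proof}

\subsection{Driving the field from the horizon.}

In this subsection $m$ is fixed. For a finitely supported probability measure $\mu$ on $\bR$ put $(\mu*\widehat P)(\lambda)=\int\widehat P(\lambda+\lambda')\,d\mu(\lambda')$. We say that $Q\in\cP$ is an {\it average} of $P$ if, apart from constant terms, $\widehat Q$ is a limit of polynomials $\mu*\widehat P$. The symbols $e$, $E$ and $\Gamma_t$ always refer to $P$.

\begin{lemma}\label{drive}
There is a constant $C$, depending only on $m$ and $n$, with the following property. Let $Q$ be an average of $P$, and put
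$$
\eta(P,Q)=C(\Lambda_P+\Lambda_Q)|P-Q|+16\|\Om_P-\Om_Q\| .
$$
Then for every $T$, every contraction $a\in\cB^P_T$ and every $S>0$,
\begin{equation}\label{driveineq}
\|(1-e)a\Om_P\|\le\eta(P,Q)+\sup_{\tau\ge0}\|(1-e)\,\si^Q_S\si^P_\tau(a)\,\Om_P\| .
\end{equation}
\end{lemma}

The essential point is that $\eta$ does not depend on the duration $S$.

\begin{proof}
{\it Step 1: the wave.} Let $F\in C_0^\infty(0,S)$ be real, and let $z(t,x)=F(t+x)$. This wave is incoming for $t<0$ and outgoing for $t>S$. Split the operator $G_t$ of (\ref{G}) as $G_t=G'_t+\dot\theta(t)$, where $\dot\theta=\int\rho\,\widehat P(z)\,dx$ is its constant term. The function $\dot\theta$ is integrable. Put
$$
Y(t)=e^{-i\theta(t)}\si^P_t(W_t[z]),\qquad \Theta=e^{iSH_P}e^{-iSH_Q}\in\cM .
$$
By Proposition \ref{moller}, $Y(t)$ has unitary limits $Y_-\in\cN_-$ and $Y_+\in\ga_+(\cO(-\infty,S))$ as $t\to-\infty$ and $t\to+\infty$. Lemma \ref{duhamel} gives
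\begin{align*}
\|(Y_--Y(0))\Om_P\|&\le\ep_1:=\int_{-\infty}^0\|G'_t\Om_P\|\,dt,\\
\|(Y(S)\Theta-Y(0))\Om_Q\|&\le\ep_2:=\int_0^S\|(G'_t+I_P-I_Q)\Om_Q\|\,dt,\\
\|(Y_+-Y(S))\Om_P\|&\le\ep_3:=\int_S^\infty\|G'_t\Om_P\|\,dt .
\end{align*}

{\it Step 2: the choice of $F$.} Given $\mu$, divide $[0,S]$ into $k$ equal cells. On each cell take a step function whose values are distributed according to $\mu$. Smooth the result on a set of measure at most $1/k$. This gives uniformly bounded $F_k\in C_0^\infty(0,S)$ such that, for every $l\ge1$,
$$
F_k^l\to\Big(\int\lambda^ld\mu\Big)\,1_{[0,S]}\qquad\text{weak-$*$ in }L^\infty .
$$
The kernel $\rho(x)\rho(y)C_m(x,y)^l$ in (\ref{kernel}) is integrable. Hence, for each $t$, $G'_t$ converges in the norm $\tn{\cdot}$ to the non-constant part of
$$
\int_{-t}^{S-t}\rho(x)\,\wick{(\mu*\widehat P-\widehat P)(\phi(x))}\,dx .
$$
By (\ref{tail}), the convergence is dominated by a multiple of $e^{-{\rm dist}(t,[0,S])}$.

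Next let $\mu*\widehat P$ tend to $\widehat Q$, with $S$ still fixed. In this limit $G'_t$ becomes $\int_{-t}^{S-t}\rho\,\wick{(Q-P)(\phi)}\,dx$. For $0\le t\le S$ this differs from $I_Q-I_P$ by the integrals over $x<-t$ and $x>S-t$. By (\ref{Nest}) and (\ref{tail}),
\begin{align}
\inf_F\,(\ep_1+\ep_2+\ep_3)&\le C'(\Lambda_P+\Lambda_Q)|P-Q|\Big(\int_{-\infty}^0\!e^t\,dt+\int_0^S\!(e^{-t}+e^{t-S})\,dt+\int_S^\infty\!e^{S-t}\,dt\Big)\nonumber\\
&\le4C'(\Lambda_P+\Lambda_Q)|P-Q| ,\label{errors}
\end{align}
where $C'$ depends only on $m$ and $n$.

{\it Step 3: comparison with the evolution of $Q$.} Put $\ep_0=\|\Om_P-\Om_Q\|$. For $b\in\cM$ we have $\Theta b\Theta^*=\si^P_S\si^Q_{-S}(b)$ and $\Theta^*b\Theta=\si^Q_S\si^P_{-S}(b)$. Each evolution preserves its own vacuum, so
\begin{equation}\label{conj}
\|\Theta b\Theta^*\Om_P\|,\ \|\Theta^*b\Theta\,\Om_P\|\ \le\ \|b\Om_P\|+2\ep_0\|b\| .
\end{equation}
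Define a unitary $g\in\cM$ by $Y_-=Y_+g\Theta$. The operator $b=Y_--Y(S)\Theta$ satisfies $\|b\|\le2$ and $\|b\Om_P\|\le\ep_1+\ep_2+2\ep_0$. Hence
$$
\|(g-1)\Om_P\|=\|(Y_-\Theta^*-Y_+)\Om_P\|\le\|b\Theta^*\Om_P\|+\ep_3\le\ep_1+\ep_2+\ep_3+6\ep_0 .
$$
For large $\tau$ the operator $a_\tau=\si^P_\tau(a)$ commutes with $Y_+$, so that $Y_-^*a_\tau Y_-=\Theta^*g^*a_\tau g\,\Theta$. By (\ref{conj}),
$$
\|(Y_-^*a_\tau Y_--\Theta^*a_\tau\Theta)\Om_P\|\le\|(g-1)\Om_P\|+\|(g^*-1)a_\tau\Om_P\|+4\ep_0 .
$$
Using (\ref{mix}) and $\Theta^*a_\tau\Theta=\si^Q_S\si^P_{\tau-S}(a)$, we obtain
\begin{equation}\label{compare}
\limsup_{\tau\to\infty}\|\big(Y_-^*a_\tau Y_--\si^Q_S\si^P_{\tau-S}(a)\big)\Om_P\|\le2(\ep_1+\ep_2+\ep_3)+16\ep_0 .
\end{equation}

{\it Step 4: the wave does not change the distance from $\cN_-$.} Since $Y_-\in\cN_-$, it commutes with $e$, and $E(a_\tau Y_-)=E(a_\tau)Y_-$. Therefore, by (\ref{mix}),
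$$
\|(1-e)Y_-^*a_\tau Y_-\Om_P\|=\|\si^P_\tau(a-E(a))\,Y_-\Om_P\|\longrightarrow\|(1-e)a\Om_P\|\qquad(\tau\to\infty).
$$
Together with (\ref{compare}) and (\ref{errors}), this proves (\ref{driveineq}) with $C=8C'$.
\end{proof}

\begin{lemma}\label{erase}
Let $P,Q\in\cP$, with $Q$ complete. Then the supremum in (\ref{driveineq}) tends to zero as $S\to\infty$.
\end{lemma}

\begin{proof}
We use the classes of sequences which enter Ocneanu's ultrapower construction \cite{AH}. Call a bounded sequence in $\cM$ {\it null} if it tends to zero $*$-strongly. Call it {\it tame} if its products with null sequences, on either side, are null. Tame sequences form a $*$-algebra which contains the constant sequences, and null sequences form an ideal in it. We write $a_k\sim b_k$ if the difference is null.

For any faithful normal state $\omega$, a bounded sequence is null exactly when $\omega(a_k^*a_k+a_ka_k^*)\to0$. So if $\si$ is one of $\si^0,\si^P,\si^Q$ and the $t_k$ are arbitrary, the map $(a_k)\mapsto(\si_{t_k}(a_k))$ and its inverse preserve null sequences. Hence they also preserve tame ones.

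Let $S_k\to\infty$ and $\tau_k\ge0$. The sequences $A_k=\si^P_{\tau_k}(a)$ and $B_k=\si^Q_{S_k}(A_k)$ are tame. We must show that $(1-e)B_k\Om_P\to0$.

Let $R_k\to\infty$ be any sequence, and put $p_k=v^P_+(R_k)\sim1$ and $q_k=v^Q_+(R_k)\sim1$. For large $k$ we have $A_k\in\cB^P_T\subset\cB^P_{-R_k}$. By (\ref{incl}),
\begin{equation}\label{late}
B_k\sim b'_k:=\si^Q_{S_k}(q_kp_k^*A_kp_kq_k^*)\in\cB^Q_{S_k-R_k},\qquad
B_k\sim b_k:=q_k^*b'_kq_k\in\cB_{-R_k}.
\end{equation}

First take $R_k=S_k/2$, and let $\ga_+^Q$ be the map $\ga_+$ of the model $Q$. Because $Q$ is complete, every $y\in\cM$ is the $*$-strong limit of a bounded sequence $y_k\in\ga^Q_+(\cO(-\infty,S_k/2))$. Hence
$$
[y,B_k]\sim[y_k,b'_k]=0 .
$$
In particular $\Gamma_tB_k\Gamma_t^*\sim B_k$ for each fixed $t$.

By a diagonal argument we can now choose a second sequence $R_k\to\infty$, growing so slowly that $\Gamma_{-2R_k}B_k\Gamma_{-2R_k}^*\sim B_k$. Applying (\ref{late}) with this sequence gives
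$$
B_k\sim\si^P_{-2R_k}(c_k),\qquad c_k:=\si^0_{2R_k}(b_k)\in\cB_{R_k}.
$$
The sequence $c_k$ is tame, and $v_k=v^P_-(R_k)\sim1$. By Lemma \ref{inter},
$$
\ga_-(c_k)\Om_P-c_k\Om_P=\ga_-(c_k)(1-v_k)\Om_P+(v_k-1)c_k\Om_P\longrightarrow0 .
$$
Thus $(1-e)c_k\Om_P\to0$. Since $e$ commutes with $U_P$, also $(1-e)B_k\Om_P\to0$.
\end{proof}

Lemmas \ref{gap}, \ref{drive} and \ref{erase} together give the following.

\begin{proposition}\label{step}
If $Q$ is a complete average of $P$, then $\Delta_P\le\eta(P,Q)$. If in addition $\eta(P,Q)<1/2$, then $P$ is complete.
\end{proposition}

\subsection{Proof of Theorem \ref{main}.}

Fix $m$ and $P$, and consider the continuous path $P_{m'}$ of (\ref{shift}), which starts at $P_m=P$. We first show that $P_{m''}$ is an average of $P_{m'}$ whenever $m''>m'$. Apart from constants,
$$
\widehat P_{m''}=K+\tfrac12(m''^2-m'^2)\lambda^2,\qquad K=e^{\frac12(c(m'')-c(m'))\partial_\lambda^2}\widehat P_{m'} .
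$$
The polynomial $K$ is the convolution of $\widehat P_{m'}$ with a Gaussian probability measure. By Gauss quadrature it equals $\mu_0*\widehat P_{m'}$ for a finitely supported probability measure $\mu_0$.

To produce the quadratic term we use rare large values. For $\alpha>0$, $\alpha'\in\bR$ and large $A$ put
$$
\mu_A=(1-w_+-w_-)\delta_0+w_+\delta_A+w_-\delta_{-A},\qquad w_\pm=\tfrac12\big(\alpha A^{2-n}\pm\alpha'A^{1-n}\big).
$$
This is a probability measure because $n\ge4$. Its moments of orders $1,\dots,n-3$ tend to zero as $A\to\infty$. Those of orders $n-2$ and $n-1$ equal $\alpha$ and $\alpha'$. The moment of order $n$ affects only the constant term of $\mu_A*K$. If $K=\sum_lK_l\lambda^l$, we get, apart from constants,
$$
\mu_A*K\longrightarrow K+\alpha\binom n2K_n\lambda^2+\big(\alpha(n-1)K_{n-1}+\alpha'nK_n\big)\lambda .
$$
Since $K_n>0$, we can choose $\alpha$ and $\alpha'$ so that this limit is $\widehat P_{m''}$. This proves the claim.

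By Proposition \ref{heavy} there is $M>m$ such that the model with mass $M$ and polynomial $P$ is complete. By (\ref{restr}), $\cN_+$ depends only on the operators $W(z)$ and on the interacting evolution. So, by Remark (c) of Section 3, $P_M$ is complete at mass $m$.

By Remark (b) of Section 3 and the compactness of $[m,M]$, there is a partition $m=m_0<m_1<\dots<m_r=M$ with $\eta(P_{m_{i-1}},P_{m_i})<1/2$ for all $i$. Applying Proposition \ref{step} $r$ times, we find that $P_{m_{r-1}},\dots,P_{m_0}=P$ are complete. \hfill$\Box$

\medskip
\noindent{\bf Remarks:}

\noindent{\bf (a)} The operator $U$ intertwines the modular conjugations of the bulk and horizon theories. On the horizon both act as the reflection $V\mapsto-V$. Hence $U$ also maps the restriction of the field to the half $V<0$, taken from the antipodal patch, to the free field there. The equivalence therefore relates the whole horizon to the Hilbert space of the whole spacetime.

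\noindent{\bf (b)} The space $\gF_\fH$ carries a positive energy representation of $SL(2,\bR)$ acting by projective maps of $V$. Conjugation by $U$ gives a representation on the interacting Hilbert space which fixes $\Om_P$ and contains $U_P(t)$ as its dilation subgroup. So the hidden symmetry found in \cite{P} for the free field survives at every coupling.

\noindent{\bf (c)} The theorem does not make the bulk field free. The Euclidean measure is not Gaussian, so $U\phi\,U^*$ is a nonlinear function of the horizon field. All the dependence on $m$ and $P$ is carried by this function.

\section{An application: scattering and thermal properties}

Let $U_1:\gF\to\gF_{\fH_1}$ be the time-reflected version of $U$. By Theorem \ref{main}, the {\it $S$-matrix of the static patch}
$$
{\bf S}=UU_1^*:\gF_{\fH_1}\to\gF_\fH
$$
is unitary. It preserves the vacuum and intertwines the static time translations. It also maps the algebra of the past boundary of the patch onto the algebra of the future boundary. The scattering problem posed in \cite{AN} thus has, for these models, a non-perturbative and asymptotically complete solution.

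The theorem also shows that all the thermal systems $(\cM,\si^P,\omega_P)$ are isomorphic to two free chiral currents at inverse temperature $2\pi$. This gives more than the return to equilibrium (\ref{mix}).

\begin{proposition}
For all $a,b\in\cM$, $[\si^P_t(a),b]\to0$ strongly as $|t|\to\infty$. In particular,
$$
\lim_{|t|\to\infty}\omega_P\big(b^*\,\si^P_t(a)^*\,b\,\si^P_t(a)\big)=\omega_P(a^*a)\,\omega_P(b^*b).
$$
\end{proposition}

\begin{proof}
Let $|t_k|\to\infty$. By Theorem \ref{main}, $a$ and $b$ are $*$-strong limits of bounded sequences $a_k$ and $b_k$ in $\ga_+(\cO(-|t_k|/2,|t_k|/2))$. In the notation of the proof of Lemma \ref{erase},
$$
[\si^P_{t_k}(a),b]\sim[\si^P_{t_k}(a_k),b_k]=0,
$$
by locality on the horizon. The correlator therefore has the same limit as $\langle b\Om_P,\si^P_t(a^*a)\,b\Om_P\rangle$, which is given by (\ref{mix}).
\end{proof}

\section{Conclusions}

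The unitary equivalence between a de Sitter field and its restriction to the cosmological horizon does not require a linear field equation. It holds for every $P(\phi)_2$ model, and the horizon theory is always the same free conformal theory. The proof gives no explicit formula for the bulk field in terms of the horizon field, and no rate for the limits in Section 6. It makes no claim about interacting fields in more than two dimensions.

\appendix
\section{Gaussian estimates}

\subsection{The interacting vacuum.}

We prove Remark (b) of Section 3. Norms and expectations ${\mathbb E}$ refer to the Gaussian measure on $S^2$, and $N$ is its number operator.

By Nelson's bound \cite{Si,BJM}, ${\mathbb E}\,e^{-p\Sigma_P}$ is finite for all $p\ge1$. It is a convex function of $P$ on the open convex set $\cP$, so it is locally bounded. It also decreases with $m$. Indeed, the field of smaller mass is the sum of the field of larger mass and an independent Gaussian field. Conditioning on the first summand turns $\Sigma_P$ into the corresponding integral for the larger mass, and Jensen's inequality applies. For the same reason $\|\Sigma_P\|_2$ decreases with $m$.

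Let $D$ be the Malliavin derivative. The chaos expansion gives $\|(N+1)^{n/2}F\|_2\le C\sum_{l\le n}\|D^lF\|_2$. By the chain rule, $D^le^{-\Sigma_P}$ is $e^{-\Sigma_P}$ times a sum of tensor products of at most $l$ derivatives of $\Sigma_P$. These derivatives lie in a finite chaos, so hypercontractivity bounds their $L^p$ norms by $C_p\|\Sigma_P\|_2$. H\"older's inequality now gives
$$
\|(N+1)^{n/2}e^{-\Sigma_P}\|_2\le C\,\|e^{-\Sigma_P}\|_4\,(1+\|\Sigma_P\|_2)^n,
$$
with $C$ depending only on $n$.

The conditional expectation onto the equator is a contraction which commutes with $N$. The image of $e^{-\Sigma_P}$ has norm at least ${\mathbb E}\,e^{-\Sigma_P}\ge1$, because ${\mathbb E}\,\Sigma_P=0$. This proves the bounds on $\Lambda_P$. The continuity of $\Om_P$ follows from H\"older's inequality and
$$
|e^{-\Sigma_P}-e^{-\Sigma_Q}|\le|\Sigma_P-\Sigma_Q|\,(e^{-\Sigma_P}+e^{-\Sigma_Q}).
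$$

\subsection{Proof of Lemma \ref{local}.}

The constants below depend on $P$. They can be chosen independent of $m$ when $m\ge1$.

{\it The horizon profile of $\phi(x)$.} The Riemann function of the Klein--Gordon equation on $dS_2$ is the Legendre function ${\sf P}_\nu(Z)$. Here $\nu=-\frac12+\sqrt{\frac14-m^2}$, and $Z$ is the Minkowski product of the two points. Following the solution with data $(0,g)$ to $\fH^>$, we find $\phi(g)=j\big(\int g(x)h_x\,dx\big)$, where
$$
h_x(u,s)=\tfrac12\,1_{\{u>-sx\}}\,{\sf P}_\nu(Z),\qquad Z=s\tanh x+\frac{e^u}{\cosh x}.
$$
So the kernels of $I_P$ are multiples of $\int\rho(x)\,h_x^{\otimes l}\,dx$, and $(h_x,h_y)_\cK=C_m(x,y)$. As usual, such integrals are limits of the expressions in which $h_x$ is mollified in $x$. The limits exist because all powers of $C_m$ are integrable.

{\it Decay of the Legendre function.} Put $\kappa=-\frac12{\rm Re}\,\nu\in(0,\frac14]$, so that $\kappa=\frac14$ for $m\ge\frac12$. Laplace's formula reads
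$$
{\sf P}_\nu(\cosh y)=\frac1\pi\int_0^\pi\Big(e^y\cos^2\frac\vartheta2+e^{-y}\sin^2\frac\vartheta2\Big)^\nu d\vartheta,\qquad y\ge0 .
$$
The bracket is at least $e^y\cos^2\frac\vartheta2$, and it is also at least $e^{-y}$. Use the first bound for the power $-3\kappa/2$ and the second for the power $-\kappa/2$. The integrand is then bounded by $e^{-\kappa y}\cos^{-3\kappa}\frac\vartheta2$, and so $|{\sf P}_\nu(Z)|\le CZ^{-\kappa}$ for $Z\ge1$. Legendre's equation gives $(Z^2-1){\sf P}'_\nu(Z)=-m^2\int_1^Z{\sf P}_\nu$. Hence $|{\sf P}'_\nu(Z)|\le Cm^2Z^{-1-\kappa}$ for $Z\ge2$.

{\it Decay of $d$.} Let $t\ge6$. By (\ref{tail}), the part of $I_P$ with $|x|>t/2$ has norm at most $Ce^{-t/2}$. Choose a smooth function $\chi$ which is $0$ on $(-\infty,-1]$ and $1$ on $[-\frac12,\infty)$. For $|x|\le t/2$ put $r_x(u,s)=\chi(u-t)h_x(u,s)$. Then $h_x-r_x$ is supported in $-t/2\le u\le t-\frac12$.

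On the support of $r_x$ we have $Z\ge\frac12e^{u-t/2}>2$ and $|\partial_uZ|\le2Z$. By (\ref{hnorm}),
$$
\|r_x\|_\cK\le C\|r_x\|_{H^1}\le C(1+m^2)\,e^{-\kappa t/2}.
$$
Let $X$ be obtained from $I_P$ by restricting the integral to $|x|\le t/2$ and replacing $h_x$ by $h_x-r_x$. It is admissible in the definition of $d(t)$. The difference $h_x^{\otimes l}-(h_x-r_x)^{\otimes l}$ is a sum of tensor products with $q\ge1$ factors $r_x$ and $l-q$ factors $h_x$. After integration, each has squared norm
$$
\iint_{|x|,|y|\le t/2}\rho(x)\rho(y)\,C_m(x,y)^{l-q}\,(r_x,r_y)_\cK^q\,dx\,dy\le C\sup_x\|r_x\|_\cK^{2q}.
$$
Therefore
\begin{equation}\label{ddecay}
d(t)\le C(1+m^2)^n\,e^{-\kappa t/2}\qquad(t\ge6).
\end{equation}
Since also $d(t)\le\tn{I_P}$ for all $t$, the function $d$ is integrable.

{\it Large mass.} For $m\ge1$ we have $(-\Delta_{S^2}+m^2)^{-1}\le m^{-1/2}(-\Delta_{S^2}+1)^{-3/4}$. The arc length measure of the equator belongs to $H^{-3/4}(S^2)$, and it dominates $\rho\,dx$. Hence $\iint\rho\rho\,C_m\le Cm^{-1/2}$. By the Schwarz inequality, for $1\le l\le n$,
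$$
\iint\rho\rho\,C_m^l\le\Big(\iint\rho\rho\,C_m\Big)^{1/2}\Big(\iint\rho\rho\,C_1^{2l-1}\Big)^{1/2}\le Cm^{-1/4}.
$$
So $d(t)\le\tn{I_P}\le Cm^{-1/8}$. Use this bound up to a time which is a large multiple of $\log m$, and (\ref{ddecay}) afterwards. We obtain $\int_0^\infty d(t)\,dt=O(m^{-1/8}\log m)$ as $m\to\infty$. \hfill$\Box$

\end{document}
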